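\documentclass[prb,amsmath,amssymb]{revtex4}
\usepackage{amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Asymptotic corrections to the eigenvalue density of Wigner-type
matrices, to all orders and on all polynomial scales}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The bulk eigenvalue density of the Gaussian unitary ensemble differs from the
semicircle law by an oscillatory term of order $1/N$. We extend this
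expansion, to all orders, to complex Hermitian matrices with independent
entries, a general variance profile and a general diagonal mean. The entries
may be discrete. The expansion nevertheless gives the expected number of
eigenvalues in every bulk interval, down to lengths which are an arbitrary
power of $1/N$. It holds pointwise as soon as the diagonal entries have
H\"older continuous densities. Only one harmonic occurs at any order. Its
leading amplitude is a ratio of determinants built from the variance profile,
multiplied by an exponential of the fourth cumulants.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns $N\times N$ Hermitian matrices
$H=\mathrm{diag}(d_1,\dots,d_N)+W$, where the $d_i$ are deterministic and the
variables $\xi_{ij}=\sqrt N\,W_{ij}$, $i\le j$, are independent and centered.
Their laws may depend on $i$, $j$ and $N$. We ask only that, for positive
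constants $c,C,C_p$,
\begin{equation}
|d_i|\le C,\qquad \E|\xi_{ij}|^p\le C_p\ \ (p\ge1),\qquad
\E\xi_{ii}^2\ge c,\qquad \E|\xi_{ij}|^2-|\E\xi_{ij}^2|\ge c\ \ (i\ne j).
\label{hyp}
\end{equation}
These are complex matrices of Wigner type. The Gaussian unitary ensemble (GUE)
is one example. Another has $\xi_{ii}$ uniform on $\{\pm1\}$ and $\xi_{ij}$
uniform on $\{\pm1,\pm\ii\}$. We put
$$
S_{ij}=\E|W_{ij}|^2,\qquad T_{ij}=\E W_{ij}^2,\qquad
K_{ij}=\E|W_{ij}|^4-2S_{ij}^2-|T_{ij}|^2,
$$
except that $T_{ii}=K_{ii}=0$.

Our object of study is the probability measure
$$
\rho_N(I)=N^{-1}\,\E\,\#\{\text{eigenvalues of $H$ in $I$}\},
$$
whose density, when there is one, is written $\rho_N(x)$. Its first
approximation $\rho(x)$ is determined by the unique solution of the Dyson
equation
\begin{equation}
\frac1{g_i(z)}=z-d_i-\sum_jS_{ij}g_j(z),\qquad \im g_i(z)\,\im z<0,
\label{dyson}
\end{equation}
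through $\av{g(z)}=\int\rho(s)(z-s)^{-1}ds$, where $\av v=N^{-1}\sum_iv_i$. We
write $P(x)=\int_{-\infty}^x\rho(s)\,ds$, and for fixed $\kappa>0$ we call
$\cB_\kappa=\{x:\rho(x)\ge\kappa\}$ the bulk.

For the GUE, $\rho(x)=\sqrt{4-x^2}/2\pi$. Proposition 1 of Garoni, Forrester
and Frankel \cite{GFF} then reads, in the present scale,
\begin{equation}
\rho_N(x)=\rho(x)-\frac{\cos 2\pi NP(x)}{4\pi^3\rho(x)^2}\,\frac1N+O(N^{-2}).
\label{gue}
\end{equation}
This formula was first found by Kalisch and Braak \cite{KB}. Ref.~\cite{GFF}
also treats the Laguerre ensemble (LUE) and the soft edge. There are analogues
for orthogonal and symplectic symmetry \cite{FFG} and for even $\beta$
\cite{DF}. Complete expansions are available for unitarily invariant ensembles
\cite{EM,LMZ}, and higher corrections at the soft edge of the classical
ensembles are studied in Refs.~\cite{Bor,FRS}. All of these works start from
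an explicit joint density of the eigenvalues.

Less is known for independent non-Gaussian entries. For Wigner matrices, the
$1/N$ correction to $\rho_N$ tested against a fixed analytic function is known
\cite{KKP,EnM}, but such a test erases the oscillation. The Kolmogorov
distance to the semicircle law is $O(1/N)$ \cite{GT}. The result closest to
ours is due to Maltsev and Schlein \cite{MS}. They prove convergence of the
density on arbitrarily short intervals, without a rate, for identically
distributed entries with a smooth density. For discrete real symmetric
matrices there is an upper bound of the right order for the probability of an
eigenvalue very near the origin \cite{CJMS}. For general variance profiles the
local law and bulk universality are known \cite{AEK1,EKS}.

We shall prove that (\ref{hyp}) alone implies, for all $J\ge2$ and $D>0$ and
every interval $I\subset\cB_\kappa$,
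\begin{equation}
\rho_N(I)=\int_I\rho^{[J]}(x)\,dx+O\big(|I|\,N^{-J/2}+N^{-D}\big),
\label{main}
\end{equation}
where
\begin{equation}
\rho^{[J]}(x)=\rho(x)+\sum_{j=2}^{J-1}N^{-j/2}
\Big\{A_j(x)+\re\big[B_j(x)e^{2\pi\ii NP(x)}\big]\Big\}.
\label{series}
\end{equation}
The coefficients are smooth and bounded uniformly in $N$, and the first two
are given in (\ref{A2}) and (\ref{B2}). Some additive error is unavoidable in
(\ref{main}), since $\rho_N$ may be purely atomic. The full statement,
including the pointwise form, is Proposition \ref{general}. We do not treat
the edge, real symmetric matrices or sample covariance matrices.

Section \ref{contour} recalls a double contour integral for the density of a
matrix with a Gaussian component. Its integrand contains characteristic
polynomials, whose averages are expanded in Section \ref{charpoly}. Section
\ref{saddle} applies the saddle point method. Section \ref{short} contains the
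main new step: even for discrete entries, the density on very short scales is,
up to any power of $1/N$, the expectation of a slowly varying function of $H$.
This lets us remove the Gaussian component by extrapolation in Section
\ref{bulk}. Section \ref{matching} compares the outcome with Ref.~\cite{GFF}.

\section{Contour integral expression for $\rho_N(x)$}
\label{contour}

Constants may depend on those in (\ref{hyp}), on $\kappa$ and on other fixed
parameters, but not on $N$ or otherwise on the laws. A quantity is
\emph{negligible} if it is $O(N^{-D})$ for every $D$. An event holds
\emph{with overwhelming probability} if its complement has negligible
probability. We write $U\prec V$, or $U=O_\prec(V)$, if for each $a>0$ we have
$|U|\le N^aV$ with overwhelming probability. Vectors are multiplied
componentwise and identified with diagonal matrices. With $G(z)=(z-H)^{-1}$,
we use three known consequences of (\ref{hyp}).

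\begin{enumerate}
\item[(a)] (Refs.~\cite{AEK2,AEK3}.) The support of $\rho$ is bounded, and
$\av g$ is bounded in the upper half plane. About each $x\in\cB_\kappa$ there
is a disc of fixed radius to which $g$ extends holomorphically from above. In
it $c\le-\im g_i\le|g_i|\le C$, and $1-g^2S$ is invertible.

\item[(b)] (Ref.~\cite{EKS}, Theorem 2.1.) Let $\eta=N^{-o(1)}$ and let $v$ be
deterministic. Simultaneously for $|\im z|\ge\eta$ and $|z|\le N^C$,
$$
G_{ij}-\delta_{ij}g_i\prec N^{-1/2},\qquad
\sum_iv_i(G_{ii}-g_i)\prec\|v\|_\infty(1+|z|)^{-2}.
$$

\item[(c)] (Ref.~\cite{EKS}, Theorem 2.2.) For $x\in\cB_\kappa$, fixed small
$\delta>0$ and $y=N^{-1+\delta}$, we have
$G_{ij}(x+\ii y)-\delta_{ij}g_i(x+\ii y)\prec(Ny)^{-1/2}$. As a standard
consequence, $[x-y,x+y]$ contains at least $cNy$ eigenvalues with overwhelming
probability.
\end{enumerate}

Define
$$
X(z)=\tr\log(z-H)-N\int\log(z-s)\rho(s)\,ds .
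$$
For $|z|\ge N$ we trivially have $X\prec N/|z|$. Integrating (b) therefore
gives $X\prec1$ throughout $|\im z|\ge\eta$.

Suppose now that
\begin{equation}
H=\hat H+\sqrt t\,\Gamma,\qquad 0<t\le t_0,
\label{divisible}
\end{equation}
where $\Gamma$ is a GUE matrix with $\E|\Gamma_{ij}|^2=1/N$, the matrix
$\hat H$ is independent of $\Gamma$ and satisfies (\ref{hyp}), and $t_0$ is a
small constant. Hats denote quantities belonging to $\hat H$. Thus
$\hat S_{ij}=S_{ij}-t/N$, while $T$ and all cumulants of order at least three
are the same for both matrices. Set
$$
\Phi(z)=\frac{(z-x)^2}{2t}+\int\log(z-s)\hat\rho(s)\,ds ,
$$
so that $e^{N\Phi(z)+\hat X(z)}=e^{N(z-x)^2/2t}\det(z-\hat H)$. The formula of
Br\'ezin and Hikami \cite{BH} and Johansson \cite{Joh} for the conditional
density is
\begin{equation}
\rho_N(x\,|\,\hat H)=\frac1{(2\pi\ii)^2t}\oint dz\int dw\,
e^{N\Phi(w)-N\Phi(z)}\,\frac{e^{\hat X(w)-\hat X(z)}}{w-z}.
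\label{double}
\end{equation}
Here $z$ encircles the spectrum of $\hat H$ positively, and $w$ runs up a
vertical line to the right of the $z$ contour.

\subsection*{Saddle points}

Let $\omega(z)=z-t\av{g(z)}$. Uniqueness in (\ref{dyson}) gives
$g=\hat g\circ\omega$ in the upper half plane. For $x\in\cB_\kappa$, the
function $\Phi$ therefore has saddle points at $z_0=\omega(x)$ and
$\bar z_0$, and
\begin{equation}
y_0:=\im z_0=\pi t\rho(x),\qquad t\Phi''(z_0)=\frac1{\omega'(x)},\qquad
\im\Phi(z_0)=\pi(1-P(x)).
\label{saddledata}
\end{equation}
For the last identity, let $x$ vary in the upper half plane. The critical
value has derivative $\av{g(x)}$ and equals $\log x+o(1)$ at infinity, so it
is $\int\log(x-s)\rho(s)\,ds$.

By (a), $\omega'=1+O(t)$ on a fixed disc about $x$. Hence $\av{\hat g}$ has a
bounded derivative near $z_0$, and it is bounded everywhere. So
$|\av{\hat g(z)}-\av{\hat g(z_0)}|\le C|z-z_0|$ on the whole upper half plane,
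and integration of $\Phi'$ gives there
\begin{equation}
\Phi(z)-\Phi(z_0)=\frac{(z-z_0)^2}{2t}\,(1+O(t)).
\label{quadratic}
\end{equation}
As in Ref.~\cite{EPRSY}, we may thus use straight contours. We move the $w$
line to $\re w=\re z_0$ and open the $z$ contour into the lines
$\im z=\pm y_0$. The pole at $w=z$ contributes
$(2\pi\ii t)^{-1}(z_0-\bar z_0)=\rho(x)$. The remaining double integral
converges absolutely at the two crossings.

\section{Asymptotics of the characteristic polynomial}
\label{charpoly}

In this section $H$ is any matrix satisfying (\ref{hyp}). Let
$\eta=N^{-o(1)}\le1/2$, let $z$ be bounded with $\im z\ge\eta$, and put
$$
\eps=N^{-1/2},\qquad \fe=e^{\lambda X(z)-\lambda X(\bar z)},\qquad
0\le\lambda\le1 .
$$
Note that $|\fe|=1$. We expand averages containing $\fe$ by iterating the
cumulant method of Ref.~\cite{KKP}. Its first steps have been applied to
characteristic functions of linear statistics in, for example,
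Refs.~\cite{LS,Lan}.

It is useful to allow vector spectral parameters $\zeta\in\mathbb C^N$ with
$\|\zeta-z_1\|_\infty\le\eta/2$, where $z_1$ is a scalar with
$|\re z_1|\le C$ and $\eta\le|\im z_1|\le N^C$. Define $G(\zeta)$ and
$g(\zeta)$ by replacing $z$ with $\zeta$, and set
$$
Z_{ab}(\zeta)=\eps^{-1}(G_{ab}-\delta_{ab}g_a),\qquad
Y_v(\zeta)=\sum_iv_i(G_{ii}-g_i),\qquad \|v\|_\infty\le\eta^{-C}.
$$
Multiplying $\zeta-H$ on both sides by $(\im z_1/\im\zeta)^{1/2}$ reduces to a
scalar parameter for another matrix satisfying (\ref{hyp}). Hence
$Z,Y\prec1$ by (b).

With $u=|\im g(\zeta)|$, the imaginary part of (\ref{dyson}) gives
$|g|^2Su=u-|g|^2|\im\zeta|\le(1-\eta^C)u$. The components of $u$ are
comparable up to a factor $\eta^{-C}$. Let a tilde refer to a second
parameter, and put $h=g\tilde g$. By the Cauchy--Schwarz inequality,
$|h|S\sqrt{u\tilde u}\le(1-\eta^C)\sqrt{u\tilde u}$. Since
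$|T_{ij}|\le S_{ij}\le C/N$, the Neumann series yields
\begin{equation}
(1-hU)^{-1}=1+\Xi,\qquad|\Xi_{ab}|\le\eta^{-C}/N,\qquad U=S\text{ or }T.
\label{stability}
\end{equation}
We define $\log\det(1-hU)$ by the corresponding convergent series.

\subsection*{The recursion}

A \emph{monomial} is $\fe$ times finitely many factors $Z$ and $Y$, each with
its own parameters. With $\partial_{ac}=\partial/\partial W_{ac}$ we have
$$
\partial_{ac}G_{ij}=G_{ia}G_{cj},\qquad \partial_{ac}X=-G_{ca},\qquad
\partial_{ac}Y_v=-\oint G_{ca}(\zeta+sv)\frac{ds}{2\pi\ii s^2}.
$$
Only boundedly many such integrals will be nested, so their radii can be taken
to be fixed powers of $\eta$.

The cumulant expansion \cite{KKP,HK} reads
$\E W_{ac}F=\sum_{k\ge1}\eps^{k+1}\E\mathcal D^k_{ac}F$. Here
$\mathcal D^k_{ac}$ is homogeneous of degree $k$ in
$\partial_{ac},\partial_{ca}$, and is linear in the cumulants of order $k+1$
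of $\xi_{ac}$. Stopping at $k$ causes an error of at most $C\eps^{k+2}$ times
the supremum of the derivatives of order $k+1$. As $\|G\|\le2/\eta$, this can
be made smaller than any power of $N$, and we omit it.

Equation (\ref{dyson}) gives $\eps Z_{ab}=g_a[(WG)_{ab}-(Sg)_aG_{ab}]$.
Writing $S_a$ for row $a$ of $S$, we obtain for any monomial $\fr$
\begin{equation}
\begin{split}
\E Z_{ab}\fr=g_a\E\Big[&\eps Y_{NS_a}G_{ab}\fr
+\eps^{-1}\sum_cT_{ac}G_{ca}G_{cb}\fr\\
&+\eps^{-1}\sum_cG_{cb}(S_{ac}\partial_{ca}+T_{ac}\partial_{ac})\fr
+\sum_{k\ge2}\eps^k\sum_c\mathcal D^k_{ac}(G_{cb}\fr)\Big].
\end{split}
\label{loop}
\end{equation}
On the right we substitute $G_{ij}=\delta_{ij}g_i+\eps Z_{ij}$. Call $c$
\emph{old} if it is an index of a factor $Z$ on the left, and \emph{new}
otherwise. A sum over new $c$ is counted as $\eps^{-2}$ times an average, and
$S,T,\Xi$ are counted as $\eps^2$.

Order monomials lexicographically by the number of factors $Y$, the number of
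factors $Z$, and minus the number of distinct indices in the factors $Z$. This
ordering has no infinite descending chain. Call a term \emph{reduced} if it
carries a positive power of $\eps$, or carries $\eps^0$ and is earlier than
the monomial being expanded. We claim that the expectation of any monomial
other than $\fe$ is a combination of reduced terms.

Suppose first that the monomial is $Z_{ab}\fr$. The first two terms of
(\ref{loop}) are divisible by $\eps$. So is the part of the third term in
which the derivative falls on $\fe$ or on a $Y$.

In the fourth term, let $n\le k$ of the factors $Z$ be differentiated. For old
$c$ the prefactor is $\eps^{k-n}$, and the term is reduced. For new $c$ it is
$\eps^{k-n-2}$, which settles the case $n\le k-2$. If $n=k$, there are at
least $k+1\ge3$ off-diagonal entries carrying the index $c$, so the term is
divisible by $\eps$. If $n=k-1$, there is at least one such entry, because
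either $G_{cb}$ is left alone or each of the $n$ factors is differentiated
exactly once. At order $\eps^0$ one $Z$ is then gained and $n+1\ge2$ are lost.

There remains the third term with the derivative on a factor
$\tilde Z_{ij}$. It replaces $Z_{ab}\tilde Z_{ij}$ by
\begin{equation}
g_a\sum_cG_{cb}\big(NS_{ac}\tilde G_{ic}\tilde G_{aj}
+NT_{ac}\tilde G_{ia}\tilde G_{cj}\big).
\label{replace}
\end{equation}
Apart from reduced terms this is
$h_a\sum_{c\text{ new}}Z_{cb}(\delta_{aj}S_{ac}\tilde Z_{ic}
+\delta_{ia}T_{ac}\tilde Z_{cj})$. If $a$ occurs three or more times, these
terms have more distinct indices and are reduced. Otherwise they are absent,
unless $a$ occurs exactly twice and in different factors.

In that last case, freeze the other indices and all vectors $v$, and write
$\fm_a$ for the monomial as a function of $a$. For $a$ distinct from the other
indices we have
$$
\E\fm_a=h_a\sum_cU_{ac}\E\fm_c+\ell_a,
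$$
with $U=S$ or $T$ and $\ell_a$ reduced. For the boundedly many remaining $a$,
let this equation define $\ell_a$. By (\ref{stability}),
$\E\fm_a=\ell_a+\sum_c\Xi_{ac}\ell_c$. This is reduced, since the exceptional
$\ell_c$ acquire a factor $\eps^2$.

Suppose next that the monomial is $Y_{v_0}\fr$ and contains no $Z$. Put $b=a$
in (\ref{loop}), multiply by $\eps v_a$ with $v=(1-Sg^2)^{-1}v_0$, and sum
over $a$. The first term becomes $Y_{Sg^2v}\fr$ plus a term divisible by
$\eps$. Moving $Y_{Sg^2v}\fr$ to the left leaves $Y_{v_0}\fr$ there. The other
terms have one $Y$ fewer, so we need only exclude negative powers of $\eps$.
There are none for $c=a$. For $c\ne a$, the second and third terms are
$\eps^{-2}$ times an average containing two off-diagonal entries. The fourth
is $\eps^{k-3}$ times an average containing $k+1$ entries, in which $a$ occurs
$k+1$ times. For $k=2$ one of these entries must be off-diagonal. This proves
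the claim.

Induction on $J$, and for fixed $J$ on the ordering, now gives for every
monomial
\begin{equation}
\E\fm=\E\fe\,\sum_{j=0}^{J-1}\eps^jc_j+O_\prec(\eps^J).
\label{monomial}
\end{equation}
Each $c_j$ is given by a formula independent of $N$. It is built from $g$,
$N\Xi$, $NS$, $NT$ and the cumulants of the $\xi_{ij}$ by means of contour
integrals and averages over indices. We make all averages unrestricted by
subtracting the omitted terms, which carry $\eps^2$. For this purpose the
arrays of higher off-diagonal cumulants are set to zero on the diagonal.

We call such quantities \emph{coefficients}. They are polynomials in $\lambda$
and in the cumulants of order at least three. They are holomorphic in $z$ and
$\bar z$, regarded as independent variables, and are bounded by $\eta^{-C}$.
The recursion is unchanged on reversing the signs of $\eps$, of $Z$ and of the
odd cumulants. So if the odd cumulants vanish and $\fm$ contains no $Z$, only
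even $j$ occur.

The \emph{$n$-fold replica} of $H$ is the $nN\times nN$ ensemble in which each
index is repeated $n$ times. The $d_i$ and the laws of the $\xi_{ij}$ are
inherited, and two different copies of $i$ are joined by a circular complex
Gaussian of variance $\E\xi_{ii}^2$. All the arrays above are then constant on
blocks. Hence $\rho$ and the coefficients are the same for $H$ and for its
replicas.

\subsection*{The leading terms}

Take $\fm_a=Z_{ab}\tilde Z_{ba}\fe$ or $Z_{ab}\tilde Z_{ab}\fe$ with $a\ne b$.
The terms $k\ge2$ of (\ref{loop}) are then $O_\prec(\eps^{k-1})$. The only
contribution of order $\eps^0$ to $\ell_a$ is $Nh_aU_{ab}h_b\E\fe$, from $c=b$
in (\ref{replace}). Therefore
\begin{equation}
\E G_{ca}\tilde G_{ac}\fe\simeq[(1-hS)^{-1}h]_{ca}\E\fe,\qquad
\E G_{ca}\tilde G_{ca}\fe\simeq[(1-hT)^{-1}h]_{ca}\E\fe,
\label{pairs}
\end{equation}
with errors $O_\prec(\eps^3)$ for $a\ne c$ and $O_\prec(\eps)$ for $a=c$. In
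the same way $\E Z_{ca}\fe\prec\eps$.

Now apply the rule for $Y$ to $X'(z_1)=Y_1(z_1)$. Differentiating
(\ref{dyson}) shows that $v=-g'/g^2$. The terms $k=2$ are $O_\prec(\eps)$,
since $\E Z_{ca}\fe\prec\eps$. Of the terms $k\ge3$, only products of four
diagonal entries survive. So
$$
\E X'(z_1)\fe=-\sum_{a,c}\frac{g_a'}{g_a}\,\E\Big[T_{ac}G_{ca}^2\fe
+G_{ca}(S_{ac}\partial_{ca}+T_{ac}\partial_{ac})\fe
+\tfrac12K_{ac}\partial_{ac}\partial_{ca}^2(G_{ca}\fe)\Big]+O_\prec(\eps),
$$
where
$$
\tfrac12\partial_{ac}\partial_{ca}^2(G_{ca}\fe)
=g_ag_c\big[g_ag_c-\lambda g_a(z)g_c(z)+\lambda g_a(\bar z)g_c(\bar z)\big]\fe
+O_\prec(\eps).
$$
Inserting (\ref{pairs}), we find the leading coefficient
$\partial_{z_1}[\mu(z_1)+\lambda\cC(z_1,z)-\lambda\cC(z_1,\bar z)]$, with
\begin{align}
\mu(z)&=\tfrac12\log\det(1-g^2T)-\tfrac14\sum_{i,j}K_{ij}g_i^2g_j^2,
\label{mean}\\
\cC(z,\tilde z)&=-\log\det(1-hS)-\log\det(1-hT)+\tfrac12\sum_{i,j}K_{ij}h_ih_j.
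\label{cov}
\end{align}

It remains to expand $\E\fe$ itself. Integrate (\ref{monomial}) for
$\fm=X'(z_1)\fe$ along the vertical rays from $z$ and $\bar z$, up to a height
$N^L$. The tail is $O_\prec(N^{1-L})$, and $J$ may be chosen after $L$. The
coefficients decay as $|z_1|^{-2}$. Indeed, after the first step each term
contains $g(z_1)$ and a further factor $g$, $Z$ or $Y$ at $z_1$, and later
steps replace such a factor only by terms which again contain one at a nearby
parameter. We obtain
$$
\frac d{d\lambda}\E\fe=\Big(2\ii\im\mu(z)-\lambda V
+\sum_{j=1}^{J-1}\eps^jc_j(\lambda)\Big)\E\fe+O_\prec(\eps^J),
$$
where $V=2\cC(z,\bar z)-\cC(z,z)-\cC(\bar z,\bar z)$. Expanding the logarithms
gives
$$
V=\sum_{n\ge1}\frac4n\sum_{i_1,\dots,i_n}
\big(S_{i_1i_2}\cdots S_{i_ni_1}+\re\, T_{i_1i_2}\cdots T_{i_ni_1}\big)
(\im g_{i_1}\cdots g_{i_n})^2+2\sum_{i,j}K_{ij}(\im g_ig_j)^2 .
$$
This is nonnegative, because for $i\ne j$ the sum
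$S_{ij}^2+|T_{ij}|^2+K_{ij}$ is the variance of $|W_{ij}|^2$. Solving the
differential equation therefore does not amplify its error term. Since the
derivatives of $X$ are Cauchy integrals of $Y_1$, we have proved the
following.

\begin{lemma}
\label{global}
Let $Q$ be a fixed product of derivatives $X^{(r)}(z)$ and $X^{(r)}(\bar z)$,
$r\ge1$. There are coefficients $c_j,c_j^*$ such that
$$
\E Q=\sum_{j<J}\eps^jc_j+O_\prec(\eps^J),\qquad
\E Qe^{2\ii\im X(z)}=e^{2\ii\im\mu(z)-V/2}\sum_{j<J}\eps^jc_j^*
+O_\prec(\eps^J).
$$
For $Q=X'(z)$ we have $c_0=\mu'(z)$, and for $Q=1$ we have $c_0^*=1$.
\end{lemma}

\section{Bulk asymptotics with a Gaussian component}
\label{saddle}

We return to (\ref{double}), with $t=N^{-o(1)}$. By (\ref{quadratic}) and
$\hat X\prec1$, the parts of the contours farther than $N^{-2/5}$ from $z_0$
and $\bar z_0$ are negligible with overwhelming probability. The segment
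$|\im w|\le y_0/4$, on which $\hat X$ is not controlled, needs a separate
argument. There $|\det(w-\hat H)|$ is largest at the endpoints, and the
Gaussian factor exceeds its endpoint value by at most $e^{Ny_0^2/32t}$. At the
endpoints (\ref{quadratic}) supplies a factor $e^{-Ny_0^2/4t}$, which
suffices.

Near each of the four pairs of saddle points, scale both displacements by
$N^{-1/2}$ and expand about the Gaussian. By Cauchy's estimate, all
derivatives of $\Phi$ and $\hat X$ there are $O_\prec(1)$. Terms which are odd
in the displacements integrate to zero. As in Ref.~\cite{GFF}, two of the
pairs give non-oscillatory terms and two give oscillatory terms. We obtain
\begin{equation}
\rho_N(x\,|\,\hat H)=\rho(x)+\sum_{l=1}^{J}N^{-l}\Big\{\alpha_l+
\re\big[\beta_le^{-2\pi\ii NP(x)+2\ii\im\hat X(z_0)}\big]\Big\}
+O_\prec(N^{-J}).
\label{conditional}
\end{equation}
Here $\alpha_l$ and $\beta_l$ are polynomials in the $\hat X^{(r)}(z_0)$,
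$r\ge1$, and their conjugates, with coefficients determined by $t$, $y_0$ and
the derivatives of $\Phi$ at $z_0$.

When $w$ and $z$ are both near $z_0$, the two Gaussian integrals give
$-2\pi\ii/N\Phi''$. The term $1/(w-z)$ is odd. The term containing $\Phi'''$
vanishes, since $w-z_0$ and $z-z_0$ have opposite second moments. This leaves
$\hat X'(z_0)$. When $w$ is near $z_0$ and $z$ is near $\bar z_0$, the
Gaussian integrals give $2\pi\ii/N|\Phi''|$, and $w-z\simeq2\ii y_0$. Adding
the conjugate pairs and using (\ref{saddledata}),
$$
\alpha_1=-\frac1\pi\im\big[\omega'(x)\hat X'(z_0)\big],\qquad
\beta_1=-\frac{|\omega'(x)|}{2\pi^2t\rho(x)} .
$$

Now average (\ref{conditional}), applying Lemma \ref{global} to $\hat H$. The
conditional density has mass one and $\alpha_l,\beta_l$ are polynomially
bounded, so the exceptional event is negligible in $L^1(dx)$. This gives an
expansion of the form (\ref{series}), with error $O_\prec(N^{-J/2})$ in
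$L^1(\cB_\kappa)$. Since $\hat\mu\circ\omega=\mu$,
\begin{equation}
A_2(x)=-\frac1\pi\frac d{dx}\im\Big[\tfrac12\log\det(1-g^2T)
-\tfrac14\sum_{i,j}K_{ij}g_i^2g_j^2\Big],
\label{A2}
\end{equation}
where from now on $g=g(x+\ii0)$.

To find $B_2$, put $\phi=-\im g/|g|$. The imaginary part of (\ref{dyson})
shows that $\phi$ is the Perron eigenvector of $|g|S|g|$, with eigenvalue one.
Write $\det'$ for the product of the nonzero eigenvalues. As $S-\hat S$ has
rank one,
$$
\det(1-|g|^2\hat S)=\frac{t\pi^2\rho^2}{\av{\phi^2}}\,{\det}'(1-|g|^2S),\qquad
\det(1-g^2\hat S)=\omega'(x)\det(1-g^2S).
$$
We insert these in $\bar B_2=\beta_1e^{2\ii\im\mu-\hat V/2}$, using
(\ref{mean}) and (\ref{cov}). Both $t$ and $\omega'$ cancel, and
\begin{equation}
B_2(x)=-\frac{\rho(x)}{2\av{\phi^2}}\;
\frac{{\det}'(1-|g|^2S)}{|\det(1-g^2S)|}\;
\frac{\det(1-|g|^2T)}{\det(1-g^2T)}\;
\exp\Big(\ii\sum_{i,j}K_{ij}\,g_ig_j\im(g_ig_j)\Big).
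\label{B2}
\end{equation}

The cancellation of $t$ persists at every order. To see this, fix $N$, $d$,
$S$, $T$ and $t<t_0$, and take laws for which $H$ has a Gaussian component of
size $t_0$. Its $n$-fold replica can be expanded using either $t$ or $t_0$,
with coefficients independent of $n$. Let $n\to\infty$. Since $P'>0$, the
Riemann--Lebesgue lemma shows that an expansion (\ref{series}) is unique, so
the two sets of coefficients agree.

Apart from the exponential in (\ref{B2}), both sets are polynomials in
finitely many cumulants of order at least three. For the laws just considered
these cumulants fill an open set: one can perturb a Gaussian density on a
compact set so as to make arbitrary small changes to finitely many moments.
The polynomials therefore coincide. We may thus always evaluate $A_j$ and
$B_j$ at $t=t_0$, whether or not $H$ has a Gaussian component. Then $\eta$ is
a constant, so they and all their $x$-derivatives are bounded uniformly in
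$N$.

Finally, use the error bound with $J+1$ in place of $J$, and absorb the last
term. The bound holds along every sequence of laws with $t=N^{-o(1)}$. Hence
an error $O(N^{-J/2})$ persists for $t\ge N^{-\theta}$ with some $\theta>0$,
since otherwise a diagonal sequence of counterexamples would have
$t=N^{-o(1)}$. We have arrived at the following.

\begin{prop}
\label{gaussian}
For each $J$ there is $\theta>0$ such that, if (\ref{divisible}) holds with
$N^{-\theta}\le t\le t_0$, then
$$
\int_{\cB_\kappa}\big|\rho_N(x)-\rho^{[J]}(x)\big|\,dx=O(N^{-J/2}).
$$
\end{prop}

\section{The density on short scales}
\label{short}

Comparison arguments for general entries lose their force just below the
eigenvalue spacing $1/N$, whereas (\ref{main}) involves much shorter scales.
To pass this barrier we express the density through a fixed finite block of
the resolvent. We then show that the high Fourier modes of the law of this
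block do not contribute.

Fix $L\ge1$ and $0<\gamma<1/10$, and put $\sigma=N^{-L}$. Let $\delta>0$ be
sufficiently small in terms of $L$ and $\gamma$, and let $k$ be a large fixed
integer, to be chosen last. Let $\cK$ be a set of $k$ indices and $\Pi$ the
corresponding coordinate projection. For $x\in\cB_\kappa$ set
$$
G_b=(x+b\Pi-H)^{-1},
$$
and let $M_b$ be its $\cK\times\cK$ block. By Schur's formula,
$M_b=(M+b)^{-1}$ for a Hermitian matrix $M$ independent of $b$. We use
$b=\ii$, $b=\ii\sigma$ and $b\in\{0,2,\dots,2k\}$. For all but countably many
$x$, the inverses used below exist almost surely, and we discard the other
$x$. The quantity of interest is
\begin{equation}
f(H)=-\pi^{-1}\im\,(G_{\ii\sigma})_{jj},\qquad j\in\cK .
\label{f}
\end{equation}

Condition (\ref{hyp}) and Taylor's formula give
\begin{equation}
\big|\E e^{\ii\re(\bar s\xi_{ij})}\big|\le e^{-c|s|^2}\qquad(|s|\le c),
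\label{cf}
\end{equation}
with $s$ real if $i=j$. We shall need nothing about larger $s$.

The matrix $R=G_\ii$ is the resolvent of a system with $k$ absorbing channels,
as in scattering theory \cite{VWZ}. Many channels make large entries of $R$
very unlikely.

\begin{lemma}
\label{absorb}
Outside an event of probability $O(N^{2+6\delta-2k\delta})$, all entries of
$R$ are $O(N^{3\delta})$.
\end{lemma}

\begin{proof}
Since $-\im R=R^*\Pi R=R\Pi R^*$, we have $|R_{ai}|^2,|R_{ia}|^2\le|R_{ii}|$
for $a\in\cK$. In particular $|R_{aa}|\le1$. It therefore suffices to bound
the $2\times2$ block belonging to two indices outside $\cK$.

Let $H^-$ be $H$ with these two rows and columns deleted, and let $A$ be the
$(N-2)\times2$ matrix formed from the deleted columns. Put
$R_0=(x+\ii\Pi-H^-)^{-1}$. By Schur's formula, the inverse of the block has
imaginary part $A^*R_0^*\Pi R_0A$. We need to bound the least singular value
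of $\Pi R_0A$ from below.

Put $y=N^{-1+\delta}$ and $R_y=(x+\ii y+\ii\Pi-H^-)^{-1}$. By (c) and the
formulas for finite rank changes, with overwhelming probability
$$
(R_y)_{ab}=\delta_{ab}\,(g_a^{-1}+\ii\Pi_{aa})^{-1}+o(1).
$$
Condition on such an $H^-$. For $u\in\mathbb C^{\cK}$,
$$
y\|R_y^*u\|^2=-\im u^*R_yu-\|\Pi R_y^*u\|^2\ge c\|u\|^2,
$$
because $\im g_a^{-1}\ge c$. The vector $v=R_0^*u$ satisfies
$R_y^*u=(1+\ii yR_y^*)v$. Since $y\|R_y\|\le1$ and
$y\|R_ye_a\|^2\le|(R_y)_{aa}|$, it follows that
$$
\|v\|\ge cy^{-1/2}\|u\|,\qquad
|v_a|\le C\|u\|+y\|R_ye_a\|\,\|v\|\le Cy^{1/2}\|v\|.
$$
Let $\Pi_1$ project onto the $k$-dimensional space of these $v$. The first
inequality gives $\|\Pi R_0w\|\ge cy^{-1/2}\|\Pi_1w\|$ for all $w$.

For a unit vector $e\in\mathbb C^2$, the coordinates of $\sqrt NAe$ are
independent and satisfy (\ref{cf}). By the second inequality, the
characteristic function of $\Pi_1\sqrt NAe$ is at most $e^{-c\|v\|^2}$ in
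modulus for $\|v\|\le cy^{-1/2}$. Esseen's inequality \cite{Ess} bounds the
probability of a ball of radius $r$ in $\mathbb R^{2k}$ by $Cr^{2k}$ times the
integral of this modulus over $\|v\|\le1/r$. Thus
$\|\Pi_1\sqrt NAe\|\le2N^{-\delta}$ has probability $O(N^{-2k\delta})$.

Also $\|\Pi_1\sqrt NA\|\le N^\delta$ with overwhelming probability. Take an
$N^{-2\delta}$-net of the unit sphere of $\mathbb C^2$, with $O(N^{6\delta})$
points. Outside probability $O(N^{6\delta-2k\delta})$, the least singular
value of $\Pi_1\sqrt NA$ is then at least $N^{-\delta}$. That of $\Pi R_0A$ is
at least $cN^{-3\delta/2}$. A union bound over pairs of indices completes the
proof.
\end{proof}

Call $H$ \emph{good} if it satisfies the conclusion of Lemma \ref{absorb} and
the following three conditions, which hold with overwhelming probability:
\begin{itemize}
\item $\max|\xi_{ij}|\le N^\delta$;
\item the estimate in (c) holds at $y=N^{-1+\delta}$ with error
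$N^{-\delta/3}$;
\item there are at least $cN^{2\delta}$ eigenvalues within $N^{-1+2\delta}$ of
$x$.
\end{itemize}
The identity $G_b=R+(\ii-b)R\Pi R+(\ii-b)^2R\Pi G_b\Pi R$ shows that
\begin{equation}
\max_{i,j}|(G_b)_{ij}|\le\Lambda:=N^{4\delta}
\qquad\text{if $H$ is good and }\|M_b\|\le4 .
\label{entries}
\end{equation}

Given a frequency $N^\gamma\le\tau\le N^{L+1}$, write $\tau=N^{a+\gamma/10}$
and set $m=\lceil4a\rceil$ and $\vartheta=N^{-a/m}$. Then
\begin{equation}
\tau\vartheta^m=N^{\gamma/10},\qquad
N^{-1/4}\le\vartheta\le N^{-\gamma/2},\qquad m\le4L+5.
\label{tuning}
\end{equation}
Independently of $H$ and of one another, assign the pairs $i\le j$ to disjoint
sets $E_1,\dots,E_m$, each with probability $p=\vartheta^2/N$. Most pairs
remain unassigned. Let $H'$ be obtained by resampling the assigned entries.
Then $H'$ has the same law as $H$.

\begin{lemma}
\label{weyl}
Let $H$ be good, let $b\in\{0,2,\dots,2k\}$, and suppose $\|M_b(H)\|\le4$.
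Conditionally on $H$, with overwhelming probability
$\|M_b(H')-M_b(H)\|\le N^{-\gamma/4}$. Moreover
$$
\E\big[e^{\ii\tr\Theta M_b(H')}\,\big|\,H\big]
$$
is negligible, uniformly over such $H$ and over Hermitian $\Theta$ with
$\tau/2\le\|\Theta\|_{\rm HS}\le2\tau$.
\end{lemma}

\begin{proof}
We use Weyl differencing, in the form of G\"otze's symmetrization inequality
\cite{Got}. Write $G=G_b(H)$, and extend $\Theta$ by zeros to an $N\times N$
matrix. The symbol $\lesssim$ means $\prec$ up to a factor $N^{C\delta}$, with
$C$ depending only on $L$. We take $\delta$ so small that all such factors are
below $N^{\gamma/100}$.

\emph{Step 1: deleting the old entries.} With overwhelming probability at most
$m\vartheta^2N$ pairs are assigned. Given their number, they may be drawn one
at a time without replacement. Set the corresponding entries of $W$ to zero in
turn, stopping if an entry of the resolvent exceeds $2\Lambda$.

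Let $W_*$ and $G_*$ be the current matrices, and let $W^e$ be the part of
$W_*$ belonging to the next pair $e$. The resolvent changes entrywise by
$-G_*W^eG_*+O(\Lambda^3N^{-1+2\delta})$, which is
$O(\Lambda^2N^{-1/2+\delta})$. The sum of $G_*W^eG_*$ over the remaining pairs
is
$$
G_*W_*G_*=G_*(x+b\Pi-d)G_*-G_* ,
$$
whose entries are $O(N\Lambda^2)$. The mean change is therefore
$O(\Lambda^3N^{-1+2\delta})$. By Azuma's inequality, with overwhelming
probability we never stop, and the final resolvent $G^\circ$ satisfies
$\max|G^\circ_{ij}-G_{ij}|\lesssim\vartheta$. In Steps 2 and 3 we condition on
such an assignment.

\emph{Step 2: inserting the new entries.} Let $V=V_1+\dots+V_m$, where $V_l$
consists of the new entries in $E_l$. An entry of $(G^\circ V)^rG^\circ$ is a
homogeneous polynomial of degree $r$ in at most $m\vartheta^2N$ independent
centered variables, with coefficients $O(\Lambda^{r+1}N^{-r/2})$. In its
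moments, only terms in which each variable occurs at least twice survive. So
each of its $L^q$ norms is $O(\Lambda(\Lambda\vartheta)^r)$.

For large fixed $n$, the matrix $(G^\circ V)^n$ is therefore smaller than any
prescribed power of $N$, with overwhelming probability. Since
$$
G_b(H')=\big(1-(G^\circ V)^n\big)^{-1}\sum_{r<n}(G^\circ V)^rG^\circ,
$$
the first assertion follows. We may also replace the phase by the real
polynomial $\Psi=\sum_{r<n}\tr\Theta(G^\circ V)^rG^\circ$, with $n>m$.

\emph{Step 3: differencing.} Let $V_l'$ be an independent copy of $V_l$, and
put $\Delta_l=V_l-V_l'$. Let $\Psi^\Delta$ be the alternating sum of $\Psi$
over the $2^m$ choices between $V_l$ and $V_l'$. Applying the Cauchy--Schwarz
inequality $m$ times gives
$$
|\E e^{\ii\Psi}|^{2^m}\le\E e^{\ii\Psi^\Delta}.
$$
Terms of degree less than $m$ cancel in $\Psi^\Delta$. Thus
$\Psi^\Delta=\cM(\Delta_1,\dots,\Delta_m)+Q$, where
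$$
\cM(U_1,\dots,U_m)=\sum_{\pi\in\mathfrak S_m}
\tr\,\Omega\,U_{\pi(1)}GU_{\pi(2)}\cdots GU_{\pi(m)},\qquad\Omega=G\Theta G .
$$
The polynomial $Q$ collects the terms of higher degree and the effect of
replacing $G^\circ$ by $G$. The moment bound of Step 2 gives
$\|Q\|_{L^q}\lesssim\tau\vartheta^{m+1}$, which is $O(N^{-\gamma/4})$ by
(\ref{tuning}).

Expand $e^{\ii Q}$ to high fixed order. It then suffices to show that
$\E\,q\,e^{\ii\cM}$ is negligible for each product $q$ of boundedly many of
the variables. Write $\cM$, as a function of its last argument $U$, in the
form $\sum_e\re(\bar s_e\sqrt N\,U_e)$. For every pair $e$ the moment bound
gives $s_e\lesssim\tau\vartheta^{m-1}N^{-1/2}$, so that
\begin{equation}
\max_e|s_e|\le N^{-1/5}
\label{small}
\end{equation}
with overwhelming probability. Integrate over the variables in $E_m$, using
(\ref{cf}) for those which do not occur in $q$. We are reduced to showing that
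\begin{equation}
\E\exp\Big(-c\sum_{e\in E_m}|s_e|^2\Big)
\label{target}
\end{equation}
is negligible. By Jensen's inequality, the expectation may now include the
assignment again.

\emph{Step 4: passing to Gaussians.} Given $E_1,\dots,E_{m-1}$, each other
pair lies in $E_m$ independently with probability at least $p$. The pairs
already used contribute $o(1)$ to $p\sum_e|s_e|^2$. Hence, up to a negligible
error, (\ref{target}) is at most
$$
2\,\E\exp\Big(-c'p\sum_e|s_e|^2\Big)\le
2\,\E\exp\big(\ii\cM(\Delta_1,\dots,\Delta_{m-1},c''\sqrt p\,\Gamma_m)\big),
$$
where $\Gamma_m$ is an independent GUE matrix.

Now treat the argument $\Delta_{m-1}$ in the same way, and continue. The bound
(\ref{small}) holds at each stage, since the variances of the entries of
$\sqrt p\,\Gamma_l$ sum to $\vartheta^2$. We conclude that (\ref{target}) is,
up to a negligible error, at most
\begin{equation}
2^m\,\E\exp\big(\ii c\,p^{m/2}\cM(\Gamma_1,\dots,\Gamma_m)\big).
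\label{allgauss}
\end{equation}
This expectation can only increase when a $\Gamma_l$ is replaced by its
orthogonal projection onto a subspace, as one sees by integrating over
$\Gamma_l$ first.

\emph{Step 5: many independent directions.} With $y=N^{-1+\delta}$ we have
$G^2\ge-y^{-1}\im(x+\ii y+b\Pi-H)^{-1}$. The $\cK\times\cK$ block of the last
resolvent is $\mathrm{diag}\,(g_a^{-1}+b)^{-1}+o(1)$. Thus
$\Pi G^2\Pi\ge cy^{-1}\Pi$, and $\Omega$ has a unit eigenvector $u_0$ with
eigenvalue $\beta$ satisfying $|\beta|\ge c\tau N^{1-\delta}$. If $m=1$, then
(\ref{allgauss}) is at most $2e^{-cp\beta^2/N}$, which is negligible.

Let $m\ge2$. By interlacing, $G$ has at least $cN^{2\delta}$ eigenvalues of
one sign with modulus at least $N^{1-2\delta}$. Intersect the span of their
eigenvectors with $\ker\Omega$, which has codimension at most $k$, and
diagonalize the compression of $G$ to this space. We obtain at least
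$N^\delta$ orthonormal vectors $u_\alpha\in\ker\Omega$, $\alpha\ge1$, with
$$
u_\alpha^*Gu_{\alpha'}=\lambda_\alpha\delta_{\alpha\alpha'},\qquad
|\lambda_\alpha|\ge N^{1-2\delta}.
$$
Project $\Gamma_1$ and $\Gamma_m$ onto the real span of the matrices
$(u_0u_\alpha^*+u_\alpha u_0^*)/\sqrt2$. Project the other $\Gamma_l$ onto
that of the $u_\alpha u_\alpha^*$. Only permutations which put $1$ and $m$ at
the two ends survive in $\cM$. The phase in (\ref{allgauss}) becomes
$\sum_\alpha\nu_\alpha n_{1\alpha}\cdots n_{m\alpha}$, where the
$n_{l\alpha}$ are independent standard normal variables and
$$
|\nu_\alpha|\ge c\,(\vartheta/N)^m|\beta|\,|\lambda_\alpha|^{m-1}
\ge cN^{\gamma/10-2m\delta}\ge1 .
$$
Each $\alpha$ contributes a factor
$\E\exp(-\nu_\alpha^2n_{1\alpha}^2\cdots n_{m-1,\alpha}^2/2)\le1-c$. The
product of these factors is negligible.
\end{proof}

\begin{lemma}
\label{smooth}
Given $D$, let $k$ be large enough. There is a smooth function $F$ on the
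Hermitian matrices, not depending on the law of $H$, such that
$$
\E f(H)=\E F(H)+O(N^{-D}),
$$
and whose partial derivatives of each order $r$ are everywhere
$O(N^{L+2\gamma r})$.
\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ be smooth and even, equal to one on $[-1,1]$ and supported
in $(-2,2)$. As $M$ has only $k$ eigenvalues, $\|M_b\|\le1$ for some
$b\in\{0,2,\dots,2k\}$. The weights $\det\chi(M_b)/\sum_{b'}\det\chi(M_{b'})$
therefore split $f$ into a sum $\sum_bf_b(M_b)$. We have
$M_{b'}=M_b(1+(b'-b)M_b)^{-1}$, also for $b'=\ii\sigma$. Hence $f_b$ is smooth
and supported in $\|M_b\|\le2$, and its derivatives of order $r$ are
$O(\sigma^{-r-1})$.

Let $f_{b,\le\tau}$ be the result of multiplying the Fourier transform of
$f_b$ by $\chi(\|\Theta\|_{\rm HS}/\tau)$. Up to a negligible error, $f_b$ is
the sum of $f_{b,\le N^\gamma}$ and the pieces
$f_{b,\tau}=f_{b,\le\tau}-f_{b,\le\tau/2}$, where $\tau=2^lN^\gamma\le N^{L+1}$
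and $l\ge1$. All these functions are $O(N^L)$ and are negligible where
$\|M_b\|>3$. Their Fourier transforms have polynomially bounded $L^1$ norms.

We compute $\E f_{b,\tau}(M_b)$ using $H'$, conditioning on $H$. If $H$ is
good and $\|M_b(H)\|\le4$, the result is negligible by Fourier inversion and
Lemma \ref{weyl}. If $H$ is good and $\|M_b(H)\|>4$, then $M$ has an
eigenvalue within $1/4$ of $-b$. Apply the first part of Lemma \ref{weyl} to a
$b'$ with $\|M_{b'}(H)\|\le1$. With overwhelming probability this eigenvalue
moves by $o(1)$, so $\|M_b(H')\|>3$ and the result is again negligible. By
Lemma \ref{absorb}, the other $H$ contribute $O(N^{-D-1})$ when $k$ is large.
So only the low frequencies matter.

Take an integer $q\ge1/\delta$ and set
$$
F(H)=\sum_bf_{b,\le N^\gamma}(M_b)\;
\chi\Big(\sum_{i,j}|N^{-5\delta}(G_b)_{ij}|^{2q}\Big),
$$
a summand being zero where $G_b$ does not exist. For good $H$, (\ref{entries})
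shows that either the cutoff equals one or the factor before it is negligible.
This proves the assertion about expectations.

On the support of the cutoff, the entries of $G_b$ are $O(N^{5\delta})$. By
H\"older's inequality, derivatives of order $r$ of the sum inside $\chi$ are
there $O(N^{5\delta r+r/q})$. Each derivative of the first factor costs at
most $N^{\gamma+10\delta}$. The derivative bounds follow.
\end{proof}

\section{Bulk asymptotics for general entries}
\label{bulk}

We now join $H$ to matrices with a Gaussian component, and extrapolate back to
$t=0$. The construction combines moment matching \cite{TV} with an analogue,
for expectations, of the reverse heat flow of Ref.~\cite{EPRSY}.

Regard an entry $\xi$ as a vector in $\mathbb R^2$, or in $\mathbb R$ on the
diagonal. Let $\xi^{\rm G}$ be the corresponding normalized GUE entry. There
is a centered variable $\xi^\sharp$ with uniformly bounded moments, with the
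same third moments as $\xi$, and with covariance
$\mathrm{Cov}\,\xi-t_0\mathrm{Cov}\,\xi^{\rm G}$. Indeed, the tensor of third
moments is a linear combination of the cubes of four fixed directions. Along
each direction take an independent two-point variable with small variance and
the required third moment. Then add a Gaussian to complete the covariance.

For $0\le t\le t_0$, let $\mathcal L_t$ be the law obtained by choosing
$\xi^\sharp$ with probability $t/t_0$ and $\xi$ otherwise, and then adding an
independent $\sqrt t\,\xi^{\rm G}$. Its first three moments do not depend on
$t$, and its cumulants are polynomials in $t$. The resulting matrix $H_t$ has
the form (\ref{divisible}) for $t>0$. It has the same $d$, $S$, $T$ and $\rho$
as $H_0=H$, and satisfies (\ref{hyp}) uniformly in $t$.

For $n\ge1$, the functional $\psi\mapsto\partial_t^n\int\psi\,d\mathcal L_t$
annihilates cubic polynomials. By the heat equation it involves derivatives of
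$\psi$ of order at most $2n$. Subtracting from $\psi$ its cubic Taylor
polynomial at the origin, we find
$$
\Big|\partial_t^n\int\psi\,d\mathcal L_t\Big|\le
C_n\max_{4\le l\le4n}\sup|\nabla^l\psi| .
$$
Differentiate $\E F(H_t)$ a total of $r$ times, with $F$ from Lemma
\ref{smooth}. Apply this bound successively to each entry whose law is
differentiated. Each such entry yields a factor $N^{-2}$, because
$W_{ij}=N^{-1/2}\xi_{ij}$, and this pays for the sum over that entry. Hence
$$
\partial_t^r\,\E F(H_t)=O(N^{L+8\gamma r}).
$$

Fix $J$, and take $\theta<1$ from Proposition \ref{gaussian}, with $\kappa/2$
in place of $\kappa$. Choose $t=N^{-\theta}$, $\gamma=\theta/16$ and $L=3J$,
and then choose $r$ with $L-\theta r/2\le-J$. The $r$th finite difference with
step $t$ is at most $t^r$ times the supremum of the $r$th derivative. With
$w_l=(-1)^{l-1}\binom rl$, Lemma \ref{smooth} now gives, for almost every
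$x\in\cB_{\kappa/2}$,
\begin{equation}
\E f(H)=\sum_{l=1}^rw_l\,\E f(H_{lt})+O(N^{-J}).
\label{extrapolate}
\end{equation}

We next relate $f$ to the spectrum. The function
$[(z+\ii\sigma\Pi-H)^{-1}]_{jj}$ is the Stieltjes transform of a probability
measure, and is bounded by $1/\sigma$. So (\ref{f}) is a probability density
in $x$. Its Fourier transform at $s\ge0$ is $(e^{-\ii sH-s\sigma\Pi})_{jj}$.
By Duhamel's formula, this is within $\sigma s$ of $(e^{-\ii sH})_{jj}$.

Let $\psi$ be supported in $\cB_{\kappa/2}$, with $0\le\psi\le1$ and
$\psi''=O(N^{2J})$. Then
$$
\Big|\int\psi f\,dx-\psi(H)_{jj}\Big|\le C\sigma\int|s\hat\psi(s)|\,ds
=O(N^{-J}).
$$
Integrate (\ref{extrapolate}) against $\psi$ and average over $j$, choosing
any $\cK\ni j$ for each $j$. Proposition \ref{gaussian} gives
$$
\int\psi\,d\rho_N=\sum_{l=1}^rw_l\int\psi\,\rho^{[J]}_{lt}\,dx+O(N^{-J/2}),
$$
where $\rho^{[J]}_s$ is (\ref{series}) for $H_s$. This depends on $s$ only
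through the higher cumulants, so its derivatives in $s$ are bounded. The sum
is therefore $\int\psi\rho^{[J]}dx+O(t^r)$.

The indicator function of an interval $I\subset\cB_\kappa$ lies between two
such functions $\psi$ which differ on a set of length $O(N^{-J})$. Hence
$\rho_N(I)=\int_I\rho^{[J]}dx+O(N^{-J/2})$. Applying this with a larger $J$,
and bounding the extra terms by $O(|I|N^{-J/2})$, proves (\ref{main}).

Suppose finally that the $\xi_{ii}$ have densities which are uniformly bounded
in some H\"older norm. Let $p_i$ be the density of $H_{ii}$. For $y>0$, the
quantity $-\pi^{-1}\im G_{jj}(x+\ii y)$ is a probability density as a function
of $H_{jj}$. Translating $x$ by $s$ amounts to translating all diagonal
entries by $-s$. The expectation therefore changes by at most
$$
\|p_j(\cdot+s)-p_j\|_\infty+\|p_j\|_\infty\sum_{i\ne j}\|p_i(\cdot+s)-p_i\|_1
\le N^C|s|^c ,
$$
where the moment bounds control the tails in the $L^1$ norms. Letting $y\to0$,
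we see that $\rho_N$ has a density with this modulus of continuity. We may
then apply (\ref{main}) to an interval about $x$ whose length is a high power
of $1/N$. This completes the proof of our main result.

\begin{prop}
\label{general}
Let $H$ satisfy (\ref{hyp}), and fix $\kappa>0$, $J\ge2$ and $D>0$. Then,
uniformly over all intervals $I\subset\cB_\kappa$,
$$
\rho_N(I)=\int_I\Big(\rho(x)+\sum_{j=2}^{J-1}
\frac{A_j(x)+\re\big[B_j(x)e^{2\pi\ii NP(x)}\big]}{N^{j/2}}\Big)dx
+O\big(|I|\,N^{-J/2}+N^{-D}\big).
$$
The functions $A_j$ and $B_j$ are determined by a finite recursion from $d$
and from cumulants of bounded order of the entries. They and all their
derivatives are bounded uniformly in $N$, and they are unchanged on passing to
a replica of $H$.The leading coefficients are (\ref{A2}) and (\ref{B2}). If all odd cumulants
vanish, then $A_j=B_j=0$ for odd $j$.

If in addition the $\xi_{ii}$ have densities which are uniformly bounded in
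some H\"older norm, then $\rho_N(x)=\rho^{[J]}(x)+O(N^{-J/2})$ uniformly on
$\cB_\kappa$.
\end{prop}

In particular, take $\xi_{ii}$ uniform on $\{\pm1\}$ and $\xi_{ij}$ uniform on
$\{\pm1,\pm\ii\}$. A bulk interval $I\ni x$ of length $N^{-100}$ then contains
on average $N|I|(\rho(x)+O(1/N))$ eigenvalues, and (\ref{series}) gives every
further correction.

\section{Matching with the GUE and LUE expansions}
\label{matching}

Let $d=0$ and $T=0$, and suppose that the rows of $S$ sum to one. Denote the
eigenvalues of $S$ by $1,s_2,\dots,s_N$, and put $\kappa_4=\sum_{i,j}K_{ij}$.
At $x=2\cos\varphi$ we have $g_i=e^{-\ii\varphi}$, and $\rho$ is the
semicircle law. Formulas (\ref{A2}) and (\ref{B2}) give
\begin{equation}
\rho^{[3]}(x)=\frac{\sin\varphi}\pi+\frac{\kappa_4\cos4\varphi}{2\pi N\sin\varphi}
-\frac{e^{-\kappa_4\sin^22\varphi}}{4\pi N\sin^2\varphi}
\prod_{l=2}^N\frac{1-s_l}{|1-s_le^{2\ii\varphi}|}\,
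\cos\Big(2\pi NP(x)-\frac{\kappa_4}2\sin4\varphi\Big).
\label{stochastic}
\end{equation}
The second term is the known smooth correction \cite{KKP,EnM}. For the GUE,
$\kappa_4$, the $s_l$ and the odd cumulants all vanish, and Proposition
\ref{general} with $J=4$ returns (\ref{gue}) with its error term.

In general, the variance profile is absent from the smooth terms of
(\ref{stochastic}), but its whole spectrum enters the amplitude of the
oscillation. This resembles the spectral determinant which Andreev and
Altshuler \cite{AA} found in the oscillatory part of the two-point function of
a disordered metal.

Two limiting cases lie outside (\ref{hyp}) and serve only as checks. As $T$
approaches its value for the Gaussian orthogonal ensemble, $\det(1-|g|^2T)$ in
(\ref{B2}) becomes $O(1/N)$. This agrees with the absence of a $1/N$
oscillation in that ensemble \cite{FFG}.

Next let $N=2n$, and let $H$ consist of two off-diagonal $n\times n$ complex
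Gaussian blocks. The positive eigenvalues then give an LUE with parameter zero
in the variable $\lambda=\cos^2\varphi$. Here $s_2=-1$ and the other $s_l$
vanish, so the product in (\ref{stochastic}) is $1/\cos\varphi$. After the
change of variable, the oscillation has amplitude
$1/(4\pi n\lambda(1-\lambda))$. This is exactly the Laguerre amplitude in
Proposition 1 of Ref.~\cite{GFF}.

\end{document}
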